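\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ind}[1]{\mathbf{1}\left(#1\right)}
\newcommand{\pr}[1]{\operatorname{\mathbf{P}}\left(#1\right)}
\newcommand{\E}[1]{\operatorname{\mathbf{E}}\left[#1\right]}
\newcommand{\vol}[1]{\operatorname{vol}\left(#1\right)}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tdet}{T_\mathrm{det}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\V{\mathcal{V}}
\def\G{\mathcal{G}}
\def\M{\mathcal{M}}
\def\F{\mathcal{F}}
\def\eps{\varepsilon}

\begin{document}

\title{The Lifetime of Annihilating Poisson Brownian Motions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two Poisson point processes in $\R^d$, the targets and the nodes, move by independent Brownian motions with arbitrary positive diffusivities. When a node comes within distance $r$ of a target, both die. We study the lifetime of a typical target. If nodes outnumber targets, its tail is $\exp(-\Theta(\sqrt t))$ for $d=1$, while for $d\geq 2$ it has the same logarithmic asymptotics as the time it takes the surplus nodes to detect a single target. If the intensities are equal, the tail is of order $t^{-\min\{d/4,1\}}$. In this case we find the exact asymptotics for $d\neq 4$, and for $d\leq 3$ we show that the system converges to a nonlinear diffusion started from white noise. The results also hold for random walks, where they extend the theorems of Bramson and Lebowitz from equal to arbitrary positive jump rates.
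\newline
MSC 2020 \emph{subject classifications.} Primary 60K35; Secondary 60G55, 60J65.
\end{abstract}

\section{Introduction}

Let $\Pi^+$ and $\Pi^-$ be independent Poisson point processes over $\R^d$ with positive intensities $\lambda_+$ and $\lambda_-$. We call their points \emph{targets} and \emph{nodes}, respectively, and refer to both as particles. Each particle $i$ follows an independent Brownian motion $Y_i$, with generator $\frac12D_+\Delta$ for a target and $\frac12D_-\Delta$ for a node. The diffusivities $D_+,D_->0$ are arbitrary. A target and a node \emph{meet} whenever they are within distance $r>0$ of each other, and if both are alive at that moment then both die. To settle simultaneous meetings, such as those at time $0$, we give the particles independent uniform labels $U_i\in[0,1]$ and treat pairs with smaller $U_i+U_j$ first. Trajectories are continued after death, but dead particles have no effect on the others.

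We treat the \emph{lattice model} at the same time. There, $\R^d$ is replaced by $\Z^d$, $\Delta$ is the discrete Laplacian, $r=0$, and volumes and integrals refer to counting measure. All the theorems below hold for both models. Constants $c,C$ may depend on $d$, $r$, $\lambda_\pm$ and $D_\pm$.

Place an extra target at the origin, and define the \emph{lifetime} $T$ as the time at which it dies. If $\rho_+(t)$ and $\rho_-(t)$ denote the intensities of targets and nodes alive at time $t$, then
$$
\rho_+(t)=\lambda_+\pr{T>t},\qquad \rho_-(t)=\rho_+(t)+\lambda_--\lambda_+ .
$$

If nodes never died, $T$ would be the \emph{detection time}, which we denote by $\tdet^\lambda$ when the nodes have intensity $\lambda$. Its tail is given by a formula from stochastic geometry~\cite{PSSS,DGRS}. For a path $g$ and a time interval $I$, let
$$
\V_I(g)=\int \pr{\text{a node started at $y$ meets $g$ during $I$}}dy .
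$$
Then, with $g$ the trajectory of a target,
\begin{equation}\label{eq:det}
\pr{\tdet^\lambda>t}=\E{e^{-\lambda\V_{[0,t]}(g)}}=\exp\left(-\Theta\Big(\frac{t}{\Psi_d(t)}\Big)\right),
\qquad
\Psi_d(t)=\begin{cases}\sqrt t,& d=1\\ \log t,& d=2\\ 1,& d\geq3.\end{cases}
\end{equation}
The mean $V(t)=\E{\V_{[0,t]}(g)}$ is the expected volume of the Wiener sausage (on the lattice, of the range) of the difference between a target and a node. It is of order $t/\Psi_d(t)$, and for $d\geq3$ the limit $k=\lim V(t)/t$ exists~\cite{DE,Spitzer}.

Peres, Sousi and Stauffer~\cite{PSS} found the scale $t/\Psi_d(t)$ again in their upper bound for the isolation time, where no formula like~\eqref{eq:det} is available. They asked whether the isolation and percolation times have tails of the same form as the detection time. We take up this question for the lifetime, where even the independence of the nodes is lost. Our first theorem, proved in Section~\ref{sec:unequal}, gives a positive answer when nodes are in the majority and $d\geq2$.

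\begin{theorem}\label{thm:unequal}
Let $\lambda_->\lambda_+$. For all $d\geq1$ there exist positive constants $c$, $C$ and $t_0$ such that
\begin{equation}\label{eq:order}
\exp\left(-C\frac{t}{\Psi_d(t)}\right)\leq\pr{T>t}\leq\exp\left(-c\frac{t}{\Psi_d(t)}\right)\quad\text{for all }t\geq t_0 .
\end{equation}
If $d\geq2$, then as $t\to\infty$
\begin{equation}\label{eq:sharp}
\log\pr{T>t}=(1+o(1))\log\pr{\tdet^{\lambda_--\lambda_+}>t}.
\end{equation}
\end{theorem}

Thus $\pr{T>t}=\exp(-\tilde c_d(1+o(1))t/\Psi_d(t))$ for all $d\geq2$. By the known asymptotics of the detection time~\cite{PSSS,DGRS}, $\tilde c_2=2\pi D_-(\lambda_--\lambda_+)$. For $d\geq3$ the constant exists because $\log\pr{\tdet^\lambda>t}$ is superadditive in $t$.

When the intensities are equal, the tail is polynomial. The next theorem is proved in Sections~\ref{sec:upper}--\ref{sec:low}.

\begin{theorem}\label{thm:equal}
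Let $\lambda_+=\lambda_-=\lambda$ and write $\rho(t)=\lambda\pr{T>t}$. Then, as $t\to\infty$,
$$
\rho(t)=\begin{cases}(\gamma+o(1))\,t^{-d/4},& d\leq3\\ \Theta(1/t),& d=4\\ (1+o(1))/(kt),& d\geq5,\end{cases}
$$
where $\gamma>0$ is the constant of Theorem~\ref{thm:limit} below.
\end{theorem}

For $d\leq3$ we can describe the whole system. Let $W$ be white noise on $\R^d$ with $\E{\langle W,\phi\rangle^2}=2\lambda\int\phi^2$. Put $\Phi(u)=D_+u_+-D_-u_-$, where $u_+$ and $u_-$ are the positive and negative parts of $u$, and consider the equation
\begin{equation}\label{eq:pde}
\partial_su=\tfrac12\Delta\Phi(u),\qquad u(0,\cdot)=W .
\end{equation}
By a \emph{solution} we mean a random function $u$ on $(0,\infty)\times\R^d$ with two properties. First, for every $p\geq1$ we have $\E{|u(s,x)|^p}\leq C_ps^{-dp/4}$ for a.e.\ $(s,x)$. Second, for every $\phi\in C_c^\infty(\R^d)$, almost surely,
$$
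\langle u(s),\phi\rangle=\langle W,\phi\rangle+\tfrac12\int_0^s\langle\Phi(u(v)),\Delta\phi\rangle\,dv\quad\text{for a.e.\ }s .
$$
Let $\eta_t^+$ and $\eta_t^-$ be the point processes of targets and nodes alive at time $t$. For $L\geq1$, define random measures on $[0,\infty)\times\R^d$ by
$$
a^L_\pm(I\times A)=L^{-d/2}\int_I\eta^\pm_{sL^2}(LA)\,ds .
$$

\begin{theorem}\label{thm:limit}
Let $d\leq3$ and $\lambda_+=\lambda_-=\lambda$. Equation~\eqref{eq:pde} has a unique solution $u$, and $u$ is a function of $W$. As $L\to\infty$, the pair $(a^L_+,a^L_-)$ converges in distribution, for the vague topology, to $(u_+\,ds\,dx,\ u_-\,ds\,dx)$. Moreover, $\E{u_+(s,x)}=\gamma s^{-d/4}$ a.e., for a constant $\gamma>0$.
\end{theorem}

So targets and nodes occupy disjoint regions in the limit. The constant $\gamma$ does not depend on $r$ and is the same in both models. If $D_+=D_-=D$, then~\eqref{eq:pde} is the heat equation and $\gamma=\sqrt{\lambda/\pi}\,(4\pi D)^{-d/4}$.

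For the lattice model with $D_+=D_-$, the orders of magnitude above and the scaling limit are due to Bramson and Lebowitz~\cite{BL91,BL01}. Their proofs use that $\eta^+_t-\eta^-_t$ evolves linearly, which fails when $D_+\neq D_-$. To our knowledge, only lower bounds on $\rho(t)$ were known in that case~\cite{CRS,JJLS}, and~\eqref{eq:sharp} is new even for equal diffusivities. In Section~\ref{sec:questions} we discuss earlier work in more detail, give an application to stable matchings, and list what remains open.

\section{Adding one particle}\label{sec:tools}

In this section we view the process as a greedy matching of trajectories. Adding a particle changes the fate of exactly one particle, and always in the same direction. This gives positive correlations, which we then use to prove a concentration inequality.

Let $\tau_{ij}$ be the first time at which target $i$ and node $j$ meet. Fix $t$, and let $\G$ be the graph with an edge $ij$ whenever $\tau_{ij}\leq t$. It is locally finite, since $V(t)<\infty$. Order its edges lexicographically by $(\tau_{ij},U_i+U_j)$. A \emph{chain} is a self-avoiding path whose edges are increasing or decreasing. Given $h>0$, let $\G_0$ consist of the edges with $\tau_{ij}=0$, and for $l\geq1$ let $\G_l$ consist of the edges with $\tau_{ij}\in((l-1)h,lh]$. We call this time interval \emph{step} $l$; step $0$ is the instant $0$.

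\begin{lemma}\label{lem:chains}
There exist $h>0$ and $C$ such that, for all $l\geq 0$ and $m\geq1$, the expected number of chains in $\G_l$ with $m$ edges, whose first vertex is in a given unit cube at the start of step $l$, is at most $C2^{-m}$. In particular, almost surely $\G$ has no infinite chain.
\end{lemma}

\begin{proof}[{\bf Proof}]
Let $\bar\lambda=\max\{\lambda_+,\lambda_-\}$. Along a chain in $\G_0$, the labels of the vertices in even positions are monotone. By the Mecke formula, the expected number is therefore at most $4\bar\lambda(\bar\lambda\vol{B(0,r)})^m/\lfloor m/2\rfloor!$.

For $l\geq1$, let $\delta_i$ be the maximal displacement of particle $i$ during step $l$. If $ij\in\G_l$, then at the start of the step $Y_i-Y_j$ lies in the shell $\{r<\|x\|\leq r+\delta_i+\delta_j\}$, whose volume we denote by $w_{ij}$. At that time the particles form Poisson processes with independent marks $\delta_i$. Apply the Mecke formula, and then the Cauchy--Schwarz inequality to separate the even edges from the odd ones. This bounds the expected number by $2\bar\lambda^{m+1}\E{w_{ij}^2}^{m/2}$, and $\E{w_{ij}^2}\to0$ as $h\to0$.

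Finally, an infinite chain would eventually stay in a single $\G_l$.
\end{proof}

Define a matching $\M$ of $\G$ by the rule that an edge is in $\M$ if and only if no smaller adjacent edge is in $\M$. By Lemma~\ref{lem:chains} and K\"onig's lemma, this recursion involves only finitely many edges when started from any given edge. The particles alive at time $t$ are the unmatched ones, and this constructs the process. Note that if a target and a node have met by time $t$, then at least one of them is dead. Also, deleting unmatched particles does not change $\M$.

We will often \emph{restrict} the system to a large cube $\Lambda$, which means that we delete all particles that start outside $\Lambda$. Whether a given particle is alive at time $t$ is decided by finitely many particles. So, at a fixed time and in a bounded region, the restricted system agrees with the full one with probability tending to $1$ as the distance from the region to $\Lambda^c$ grows.

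\begin{lemma}\label{lem:addone}
Add an independent particle $v_0$ at a given point. Almost surely, the set of particles alive at time $t$ changes by exactly one particle $v$. Either $v$ has the type of $v_0$ and joins the set, or $v$ has the opposite type and leaves it. Moreover,
\begin{equation}\label{eq:speed}
\pr{\|Y_v(t)-Y_{v_0}(0)\|>t\log^3t}\to0\quad\text{as }t\to\infty .
\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof}]
Let $\M'$ be the new matching. An edge of $\M\triangle\M'$ that does not contain $v_0$ is rejected by one of the two matchings, so it is adjacent to a smaller edge of $\M\triangle\M'$. Passing repeatedly to a smaller edge, we reach $v_0$ after finitely many steps. Hence $\M\triangle\M'$ is an increasing chain $v_0,v_1,\ldots,v_m$, with $m\geq0$, whose edges are alternately in $\M'$ and $\M$. The first assertion follows with $v=v_m$.

For~\eqref{eq:speed}, suppose that $v_0$ starts at the origin. By Lemma~\ref{lem:chains} and the union bound, with probability $1-o(1)$ the following holds in every step $l\leq t/h+1$. No chain in $\G_l$ that starts in $B(0,t^2)$ has more than $C\log t$ edges, and no particle that visits $B(0,t^2)$ during the step moves more than $\log t$ in it. Follow $v_0$ until it meets $v_1$, then $v_1$ until it meets $v_2$, and so on. On the event above we travel at most $C\log^2t$ per step.
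\end{proof}

Call a function of the configuration \emph{increasing} if adding a target cannot decrease it and adding a node cannot increase it. By Lemma~\ref{lem:addone}, $\eta^+_t(A)$ and $-\eta^-_t(A)$ are increasing for every set $A$. So is the indicator that no node alive at time $t$ has its trajectory in a given set of paths. The Harris--FKG inequality~\cite[Theorem~20.4]{LP} states that square-integrable increasing functions are positively correlated. We apply it to restricted systems, and transfer it to the full system by taking limits.

Below, cubes are half-open, and on the lattice they have integer side length.

\begin{lemma}\label{lem:conc}
For every $t\geq0$, every cube $Q$ and every $\beta\in\R$,
$$
\log\E{\exp\Big(\beta\big(\eta^\pm_t(Q)-\rho_\pm(t)\vol{Q}\big)\Big)}\leq(\lambda_++\lambda_-)\vol{Q}\big(e^{|\beta|}-1-|\beta|\big).
$$
In particular, $\Var\eta^\pm_t(Q)\leq(\lambda_++\lambda_-)\vol{Q}$.
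\end{lemma}

\begin{proof}[{\bf Proof}]
We treat the targets, the nodes being symmetric. Restrict the system to a cube $\Lambda$ tiled by $N^d$ translates of $Q$, and let $S$ be the total number of targets alive at time $t$. Adding a particle changes $S$ by at most $1$. Reveal the particles at independent uniform times in $[0,1]$. The Doob martingale of $S$ is then a compensated sum of jumps of size at most $1$, which arrive at rate $(\lambda_++\lambda_-)\vol{\Lambda}$. Hence
\begin{equation}\label{eq:total}
\log\E{e^{\beta(S-\E{S})}}\leq(\lambda_++\lambda_-)N^d\vol{Q}\big(e^{|\beta|}-1-|\beta|\big).
\end{equation}
Write $S=\sum_jS_j$, where $S_j$ counts the living targets in the $j$th tile and one further term counts those outside $\Lambda$. The functions $e^{\beta S_j}$ are positive and all monotone in the same direction. By the FKG inequality, the left-hand side of~\eqref{eq:total} is at least $\sum_j\log\E{e^{\beta(S_j-\E{S_j})}}$. Every term of this sum is nonnegative, by Jensen's inequality. Each $S_j$ is dominated by a Poisson variable, so the terms for tiles far from $\Lambda^c$ converge to the quantity we want to bound. Divide by $N^d$ and let $N\to\infty$. The variance bound follows by letting $\beta\to0$.
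\end{proof}

We will use the local central limit theorem and the standard bound $p_s(x)\leq Cs^{-d/2}e^{-c\|x\|/\sqrt s}$, $s\geq1$, for the transition density $p_s$ of a particle or of the difference of two particles. We let $\F_t$ be the $\sigma$-field generated by the labels and by the trajectories up to time $t$.

\section{More nodes than targets}\label{sec:unequal}

We first explain the idea behind Theorem~\ref{thm:unequal}. The extra target can survive only if its path is missed by all surviving nodes. We replace this path by a periodic array of copies. By the FKG inequality, the probability that all copies are missed is at least the product of the individual probabilities. On the other hand, if the array is so dense that most nodes meet it, then this event requires more deaths than there are targets. One node searches a volume of order
$$
n=t/\Psi_d(t)
$$
by time $t$, so one copy per volume $cn$ is enough. For~\eqref{eq:sharp} we apply the same argument to many paths at once. It shows that too few targets survive to shield the extra target from the surplus nodes.

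Fix bounded deterministic paths $g_1,\ldots,g_M$ on $[0,s]$ and a large integer $\ell$. Project them to the torus obtained by reducing modulo $\ell\Z^d$. Let $\theta$ be the probability that a node, started at a uniform point of the torus, meets one of the projected paths by time $s$.

\begin{lemma}\label{lem:array}
Let $A$ be the event that no node alive at time $s$ has met any of $g_1,\ldots,g_M$. If $\theta\lambda_->\lambda_+$, then
$$
\pr{A}\leq\exp\left(-\ell^d\big(\sqrt{\theta\lambda_-}-\sqrt{\lambda_+}\big)^2\right).
$$
\end{lemma}

\begin{proof}[{\bf Proof}]
Restrict the system to a cube $\Lambda$ of side $N\ell$. Consider the $(1-o(1))N^d$ points $x\in\ell\Z^d\cap\Lambda$ at distance at least $\sqrt N$ from $\Lambda^c$. Let $A_x$ be the event $A$ for the paths $x+g_i$. These events are increasing, so
$$
\pr{\textstyle\bigcap_xA_x}\geq(\pr{A}-o(1))^{(1-o(1))N^d}.
$$
Let $N_+$ be the number of targets, and $N_-$ the number of nodes whose trajectory meets one of the translated paths. These are independent Poisson variables with means $m_+=\lambda_+(N\ell)^d$ and $m_-=(\theta+o(1))\lambda_-(N\ell)^d$. On $\bigcap_xA_x$, all the $N_-$ nodes are dead, and so $N_+\geq N_-$. By Chernoff's bound, this has probability at most $\exp(-(\sqrt{m_-}-\sqrt{m_+})^2)$. Take logarithms, divide by $N^d$ and let $N\to\infty$.
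\end{proof}

\begin{lemma}\label{lem:hit}
Let $H\geq1$ be an integer, with $H=1$ if $d=1$. Suppose that, for all $u$ in a set $I\subseteq[0,s]$ of measure at least $s/2$, some $H$ of the points $g_1(u),\ldots,g_M(u)$ are at mutual distances at least $\ell^{1-1/H}$ in the torus. Then, for $\ell\geq\ell_0(H)$ and a constant $C$ that does not depend on $H$,
$$
1-\theta\leq C\,\frac{\ell^d\,\Psi_d(\ell^2)}{Hs}.
$$
\end{lemma}

\begin{proof}[{\bf Proof}]
Call these points $z_1(u),\ldots,z_H(u)$ and let $b=\vol{B(0,r)}$. For a node $Y$ started uniformly in the torus, put
$$
Z=\int_I\sum_{j\leq H}\ind{Y(u)\in B(z_j(u),r)}du .
$$
Then $\E{Z}\geq Hsb/(2\ell^d)$. By the Markov property, $\Var Z\leq2\E{Z}\int_0^\infty f(v)\,dv$, where
$$
f(v)=\sup_{y,u}\sum_{j\leq H}\Big(\mathbf P_y\big(Y(v)\in B(z_j(u),r)\big)-b\ell^{-d}\Big)_+ .
$$
For $v\geq\ell^2$ the walk on the torus has mixed, and $f(v)\leq CH\ell^{-d}e^{-cv/\ell^2}$. At most one of the $H$ points is within distance $\ell^{1-1/H}/3$ of $y$, so for $v\leq\ell^2$
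$$
f(v)\leq C(1+v)^{-d/2}\Big(1+(H-1)\exp\big(-c\ell^{1-1/H}/\sqrt{1+v}\big)\Big).
$$
The integral over $[0,\ell^2]$ of the term containing $H-1$ is at most $C\log\ell+CH$ if $d=2$, and it tends to $0$ as $\ell\to\infty$ if $d\geq3$. Therefore $\int f\leq C\Psi_d(\ell^2)$ for $\ell\geq\ell_0(H)$. Now use $1-\theta\leq\pr{Z=0}\leq\Var Z/\E{Z}^2$.
\end{proof}

\begin{proof}[{\bf Proof of~\eqref{eq:order}}]
The extra target survives if it meets no node at all, so the lower bound follows from~\eqref{eq:det}. For the upper bound, condition on its path $g$. If $T>t$, then it has not changed the matching, and the event $A$ of Lemma~\ref{lem:array} holds with $M=1$, $g_1=g$ and $s=t$. Take $\ell=\lfloor\delta n^{1/d}\rfloor$ with $\delta\in(0,1)$. Then $\ell^2\leq t$, and Lemma~\ref{lem:hit} with $H=1$ gives $1-\theta\leq C\delta^d$. For a small enough $\delta$ we have $\theta\lambda_-\geq(\lambda_++\lambda_-)/2$. Lemma~\ref{lem:array} then gives $\pr{A}\leq e^{-cn}$, uniformly in $g$.
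\end{proof}

For the rest of this section let $d\geq2$, fix $\delta\in(0,1/4)$, and set
$$
s=\delta t,\qquad M=\lceil n/\log t\rceil,\qquad\eps=\lambda_--\lambda_+ .
$$
We call an event \emph{negligible} if, for every $K$, its probability is at most $e^{-Kn}$ for all large $t$.

\begin{lemma}\label{lem:few}
Let $N$ be the number of targets that start in $B(0,10t^2)$ and are alive at time $s$. Then $\{N\geq M\}$ is negligible.
\end{lemma}

\begin{proof}[{\bf Proof}]
Add $M$ targets at arbitrary points, with trajectories $g_1,\ldots,g_M$. If all of them are alive at time $s$, then they have not changed the matching, and the event $A$ of Lemma~\ref{lem:array} holds. Bounding $\pr{N\geq M}$ by the $M$th factorial moment and using the Mecke formula, we get
\begin{equation}\label{eq:fact}
\pr{N\geq M}\leq(Ct^{2d})^M\sup\pr{A}\leq e^{3dn}\sup\pr{A}.
\end{equation}
Here the supremum is over the starting points, and $\pr{A}$ is averaged over the paths $g_i$.

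Fix $K$ and take $\ell=\lceil(Kn)^{1/d}\rceil$. For large $t$ we have $\ell^2\leq t$, and $J=\lfloor s/\ell^2\rfloor\to\infty$. Choose $H=H(K,\delta)$ so large that the conclusion of Lemma~\ref{lem:hit} implies $\theta\lambda_-\geq(\lambda_++\lambda_-)/2$. Call a time $u$ \emph{bad} if no $H$ of the points $g_i(u)$ are at mutual distances at least $\ell^{1-1/H}$ in the torus. If the bad times have measure at most $s/2$, then Lemma~\ref{lem:array} gives $A$ conditional probability at most $e^{-cKn}$, where $c$ depends only on $\lambda_\pm$.

At a bad time, all $M$ points are within distance $\ell^{1-1/H}$ of a set of fewer than $H$ of them. Given the paths up to time $u-\ell^2$, the points $g_i(u)$ are independent, with densities at most $C\ell^{-d}$ on the torus. So the conditional probability that $u$ is bad is at most
$$
M^H\big(CH\ell^{-d/H}\big)^{M-H}\leq e^{-c'n},
$$
with $c'=c'(H)>0$, because $M\log\ell\geq cn$. Hence, for each $u\in[0,\ell^2)$, the probability that at least $J/4$ of the times $u+j\ell^2$, $1\leq j<J$, are bad is at most $2^Je^{-c'nJ/4}$. If the bad times have measure more than $s/2$, then this happens for at least a fraction $1/12$ of all $u\in[0,\ell^2)$. By Markov's inequality, this last event is negligible. Thus $\pr{A}\leq2e^{-cKn}$ for large $t$. Since $K$ is arbitrary, the lemma follows from~\eqref{eq:fact}.
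\end{proof}

\begin{proof}[{\bf Proof of~\eqref{eq:sharp}}]
Let $g$ be the path of the extra target, and write $\V=\V_{[2s,t]}(g)$ and $z(u)=\pr{\tdet^\eps>u}$. Then $\E{e^{-\eps\V}}=z(t-2s)$. The variables $\V_{[0,2s]}(g)$ and $\V$ are independent, and their sum is at least $\V_{[0,t]}(g)$. Since $V(2s)\leq C\delta n$, Jensen's inequality gives
\begin{equation}\label{eq:z}
z(t)\leq z(t-2s)\leq e^{C\delta n}z(t).
\end{equation}
In this proof $C$ does not depend on $\delta$. Recall also that $-\log z(t)=\Theta(n)$.

Let $q_0(y)$ and $q(y)$ be the probabilities that a node meets $g$ during $[2s,t]$, given that it is at $y$ at time $2s$ and at time $s$, respectively. Then $q=p_s*q_0$ and $\int q=\int q_0=\V$. In the system without the extra target, let $X$ be the number of nodes alive at time $s$ whose trajectory meets $g$ during $[2s,t]$. Given $g$ and $\F_s$, it is a sum of independent indicators with total mean $\langle\eta^-_s,q\rangle$.

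\emph{Lower bound.} The extra target survives if $X=0$ and no node meets $g$ during $[0,2s]$. Both events are increasing. By the FKG inequality and Jensen's inequality,
$$
\pr{T>t\mid g}\geq\exp\left(-\lambda_-\V_{[0,2s]}(g)+\rho_-(s)\int\log(1-q(y))\,dy\right).
$$
By~\eqref{eq:order}, $\rho_-(s)\to\eps$. On the event $\{\V\leq Kn\}$ we have $\sup q\leq Cs^{-d/2}Kn\to0$, so the second term in the exponent is $-\eps\V-o(n)$. For a large constant $K$,
$$
\E{e^{-\eps\V}\ind{\V\leq Kn}}\geq z(t)-e^{-\eps Kn}\geq z(t)/2 .
$$
Averaging over $g$, we obtain $\pr{T>t}\geq e^{-C\delta n-o(n)}z(t)$.

\emph{Upper bound.} Tile space by cubes of side $R=\lceil\sqrt t/(\log t)^{1/4}\rceil$, so that $R=o(\sqrt s)$ and $R^d/n\to\infty$. Outside a negligible event, the following all hold:
\begin{enumerate}
\item[(a)] $g$ stays in $B(0,t^2)$ up to time $t$;
\item[(b)] no particle that visits $B(0,10t^2)$ by time $t$ moves more than $t^2$ from its starting point in this time;
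\item[(c)] $\eta^-_s(Q)\geq(1-\delta)\eps\vol{Q}$ for every tile $Q$ that meets $B(0,10t^2)$;
\item[(d)] $N<M$.
\end{enumerate}
Indeed, (a) and (b) fail with probability at most $e^{-ct^2}$, (c) follows from Lemma~\ref{lem:conc} because $\rho_-(s)\geq\eps$, and (d) is Lemma~\ref{lem:few}.

If $T>t$, then each of the $X$ nodes dies during $(s,t]$, together with a different target that was alive at time $s$. By (a) and (b), these targets start in $B(0,10t^2)$, so $X<M$ by (d).

By (c) and the local central limit theorem, $\eta^-_s*p_s\geq(1-2\delta)\eps$ on $B(0,5t^2)$ for large $t$. By (a), the integral of $q_0$ outside this ball is at most $1$. Therefore $\langle\eta^-_s,q\rangle\geq(1-2\delta)\eps(\V-1)$. On (a) and (c), Markov's inequality applied to $\delta^X$ gives
$$
\pr{X<M\mid g,\F_s}\leq\delta^{-M}e^{-(1-\delta)\langle\eta^-_s,q\rangle}\leq e^{o(n)-(1-3\delta)\eps\V}.
$$
Averaging over $g$ and using Jensen's inequality, we get $\pr{T>t}\leq e^{o(n)}z(t-2s)^{1-3\delta}$. Now use~\eqref{eq:z}, and let $\delta\to0$ in both bounds.
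\end{proof}

\section{Proof of the upper bound for equal intensities}\label{sec:upper}

In this section and the next two, $\lambda_+=\lambda_-=\lambda$, and both types have intensity $\rho(t)$. We show here that
\begin{equation}\label{eq:upper}
\rho(t)\leq Ct^{-\min\{d/4,1\}}\quad\text{for all }t>0 .
\end{equation}
By Lemma~\ref{lem:conc}, a cube of side $R$ contains many particles of both types as soon as $\rho R^d\gg R^{d/2}$. The next lemma shows that they then annihilate quickly. Put $A(R)=R^{d-2}\Psi_d(R^2)$.

\begin{lemma}\label{lem:annih}
Let $Q$ be a cube of side $R\geq R_0$, where $R_0$ is a constant, and let $m=\min\{\eta^+_t(Q),\eta^-_t(Q)\}$. Then
$$
R^d\big(\rho(t)-\rho(t+2R^2)\big)\geq c\,\E{\frac{m^2}{A(R)+m}}.
$$
\end{lemma}

\begin{proof}[{\bf Proof}]
Condition on $\F_t$, and choose $m$ living targets and $m$ living nodes in $Q$. For two chosen particles $i,j$ of opposite types, let $Z_{ij}$ be the amount of time in $[t+R^2,t+2R^2]$ during which $\|Y_i-Y_j\|\leq r$. Put $Z_i=\sum_jZ_{ij}$. The heat kernel estimates give, for $j\neq j'$,
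$$
\E{Z_{ij}}\geq cR^{2-d},\qquad\E{Z_{ij}^2}\leq CR^{2-d}\Psi_d(R^2),\qquad\E{Z_{ij}Z_{ij'}}\leq CR^{4-2d},
$$
where for the last bound we condition on $Y_i$. Hence $\E{Z_i^2}\leq CmR^{4-2d}(A(R)+m)$.

Let $\mathcal D$ be the set of chosen particles that are dead at time $t+2R^2$. If $Z_{ij}>0$, then $i$ or $j$ is in $\mathcal D$. So the sum of $Z_{ij}$ over all pairs is at most $\sum_{i\in\mathcal D}Z_i$, and by the Cauchy--Schwarz inequality
$$
\big(cm^2R^{2-d}\big)^2\leq\E{|\mathcal D|}\sum_i\E{Z_i^2}\leq C\,\E{|\mathcal D|}\,m^2R^{4-2d}(A(R)+m).
$$
Now remove the conditioning. By translation invariance, $\E{|\mathcal D|}\leq2R^d(\rho(t)-\rho(t+2R^2))$.
\end{proof}

\begin{proof}[{\bf Proof of~\eqref{eq:upper}}]
Let $\beta=\min\{d/4,1\}$ and $R=\lceil K\rho(t)^{-1/(2\beta)}\rceil$, where $K$ is a large constant. Then $R\geq R_0$ and
$$
\rho(t)R^d\geq K^{2\beta}\max\{R^{d/2},R^{d-2}\}\geq A(R).
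$$
By Lemma~\ref{lem:conc}, $\E{m}\geq\rho(t)R^d-2\sqrt{2\lambda R^d}\geq\rho(t)R^d/2$. The function $x^2/(A(R)+x)$ is convex and increasing, so Lemma~\ref{lem:annih} gives $\rho(t+2R^2)\leq(1-c)\rho(t)$. Thus $\rho$ spends time at most $Cx^{-1/\beta}$ in any interval $((1-c)x,x]$ with $x\leq\lambda$. Summing a geometric series proves~\eqref{eq:upper}.
\end{proof}

\section{Asymptotics in $d\geq4$}\label{sec:high}

Here we derive the rate equation $\rho'\approx-k\rho^2$. One inequality comes from the negative correlation between targets and nodes. The other holds when $d\geq5$, because the total amount of correlation is bounded.

For $\sigma,\sigma'\in\{+,-\}$, write
\begin{equation}\label{eq:two}
\E{\eta^\sigma_t(dx)\,\eta^{\sigma'}_t(dy)}=\rho(t)^2\,dx\,dy+\sigma\sigma'\,dx\,\kappa_{\sigma\sigma'}(dy-x).
\end{equation}
By the FKG inequality, each $\kappa_{\sigma\sigma'}$ is a nonnegative measure. Its total mass is at most $2\lambda$, as we see by applying the variance bound of Lemma~\ref{lem:conc} to large cubes. The FKG inequality also gives
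\begin{equation}\label{eq:three}
\E{\eta^\sigma_t(dx)\,\eta^{-\sigma}_t(dy)\,\eta^{-\sigma}_t(dy')}\leq\rho(t)\,dx\;\E{\eta^{-\sigma}_t(dy)\,\eta^{-\sigma}_t(dy')}.
\end{equation}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:equal} for $d\geq4$}]
A target that dies during $(t,t+s]$ meets a node that was alive at time $t$. So~\eqref{eq:two} gives $\rho(t)-\rho(t+s)\leq\rho(t)^2V(s)$. For fixed $s$ and $t\to\infty$, it follows that $1/\rho(t+s)-1/\rho(t)\leq V(s)+o(1)$. Summing, and then letting $s\to\infty$, we get
$$
\liminf_{t\to\infty}t\rho(t)\geq1/k .
$$
Together with~\eqref{eq:upper}, this settles the case $d=4$.

Now let $d\geq5$, and write $\rho=\rho(t)=\Theta(1/t)$. Take $s=t^{6/7}$ and $s_0=t^{5/6}$, so that
$$
s_0=o(s),\qquad\rho s=o(1),\qquad s_0^{-d/2}=o(\rho^2).
$$
We consider only particles that are alive at time $t$. Let $N_1$ be the intensity of pairs of opposite types whose trajectories meet during $[t+s_0,t+s]$. Let $N_2$ be the intensity of triples $(i,j,j')$ with $j\neq j'$ such that $i$ meets $j$ during $[t+s_0,t+s]$ and meets $j'$ during $[t,t+s]$. The two particles of a pair that is not part of such a triple annihilate each other. Hence
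$$
\rho(t)-\rho(t+s)\geq N_1-N_2 .
$$

The probability that a pair meets during $[t+s_0,t+s]$, as a function of its relative position at time $t$, has integral $V(s-s_0)$. By the Markov property at time $t+s_0$, it is bounded by $Cs_0^{-d/2}V(s-s_0)$. So~\eqref{eq:two} gives
$$
N_1\geq V(s-s_0)\big(\rho^2-Cs_0^{-d/2}\big)=(1+o(1))k\rho^2s .
$$

To bound $N_2$, condition on the increments of $Y_i$ after time $t$. Let $q_1$ and $q_2$ be the two meeting probabilities, as functions of the positions of $j$ and $j'$ at time $t$. Put $\V=\int q_2$. As before, $\int q_1\leq\V$ and $\sup q_1\leq Cs_0^{-d/2}\V$. Cutting $[t,t+s]$ into unit intervals and using Minkowski's inequality, we see that $\E{\V^2}\leq Cs^2$. By~\eqref{eq:two} and~\eqref{eq:three},
$$
N_2\leq2\rho\big(\rho^2+Cs_0^{-d/2}\big)\E{\V^2}\leq C\rho^3s^2=o(\rho^2s).
$$
Therefore $1/\rho(t+s)-1/\rho(t)\geq(1-o(1))ks$. Summing along the sequence $t_{j+1}=t_j+t_j^{6/7}$ and using that $\rho$ is monotone, we obtain $\limsup t\rho(t)\leq1/k$.
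\end{proof}

\section{Scaling limit in $d\leq3$}\label{sec:low}

The proof has three parts. Annihilation preserves the difference between targets and nodes, which gives a conservation law for every limit point. Lemma~\ref{lem:annih} shows that the two types do not coexist in the limit, which turns this law into~\eqref{eq:pde}. Finally, the time integral of the difference of two solutions obeys a maximum principle, which gives uniqueness.

Let $\xi_t=\eta^+_t-\eta^-_t$, and let $\xi_{0-}=\Pi^+-\Pi^-$ be the signed configuration before any deaths. For $\phi\in C_c^\infty(\R^d)$ write $\phi_L=\phi(\cdot/L)$, and define $W^L$ by $\langle W^L,\phi\rangle=L^{-d/2}\langle\xi_{0-},\phi_L\rangle$. Then $W^L$ converges in distribution to $W$ in $H^{-d}_{\mathrm{loc}}(\R^d)$. Put $\rho^L(s)=L^{d/2}\rho(sL^2)$. By~\eqref{eq:upper}, $\rho^L(s)\leq Cs^{-d/4}$.

\begin{lemma}\label{lem:moments}
For every $p\geq1$, $t\geq2$ and bounded Borel set $S$, we have $\|\eta^\pm_t(S)\|_p\leq C_p(\vol{S}t^{-d/4}+1)$.
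\end{lemma}

\begin{proof}[{\bf Proof}]
Let $Q$ be a cube of side $\lceil\sqrt t\rceil$. By~\eqref{eq:upper} and Lemma~\ref{lem:conc} with $\beta=\vol{Q}^{-1/2}$, we have $\|\eta^\pm_{t/2}(Q)\|_p\leq C_pt^{d/4}$. Summing over a tiling by such cubes gives $\|\eta^\pm_{t/2}*p_{t/2}(x)\|_p\leq C_pt^{-d/4}$ for every $x$. Given $\F_{t/2}$, the count $\eta^\pm_t(S)$ is at most a sum of independent indicators with total mean $\mu=\int_S\eta^\pm_{t/2}*p_{t/2}$. The $L^p$ norm of such a sum is at most $C_p(\mu+1)$.
\end{proof}

\begin{lemma}\label{lem:conserve}
Let $\phi\in C_c^\infty(\R^d)$. As $L\to\infty$, uniformly for $s$ in compact subsets of $(0,\infty)$,
$$
\E{\bigg|L^{-d/2}\langle\xi_{sL^2},\phi_L\rangle-\langle W^L,\phi\rangle-\frac12\int_{[0,s]\times\R^d}\Delta\phi\;d\big(D_+a^L_+-D_-a^L_-\big)\bigg|}\to0 .
$$
\end{lemma}

\begin{proof}[{\bf Proof}]
Let $t=sL^2$ and $t_1=L^{3/4}$. The variable $F=\langle\xi_{t_1}-\xi_{0-},\phi_L\rangle$ has mean zero. By Lemma~\ref{lem:addone}, adding a particle at $x$ changes $F$ by $\pm(\phi_L(x+\zeta)-\phi_L(x))$, where the law of $\zeta$ depends only on the type of the particle. By~\eqref{eq:speed}, $\zeta/L\to0$ in probability. The Poincar\'e inequality~\cite[Theorem~18.7]{LP} bounds $\Var F$ by the integrated mean square of this change. So
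$$
\E{F^2}\leq CL^d\max_\pm\E{\min\{1,\|\zeta\|^2/L^2\}}=o(L^d).
$$

Next, apply Dynkin's formula to each particle, stopped at its death. This gives
$$
\langle\xi_t-\xi_{t_1},\phi_L\rangle=\frac12\int_{t_1}^t\langle D_+\eta^+_v-D_-\eta^-_v,\Delta\phi_L\rangle\,dv+\mathcal N-\mathcal J .
$$
Here $\mathcal N$ is a martingale term, with $\E{\mathcal N^2}\leq CL^{d-2}\int_0^t\rho\leq CL^{d/2}$. The term $\mathcal J$ is the sum of $\phi_L(Y_i(\tau_{ij}))-\phi_L(Y_j(\tau_{ij}))$ over the pairs that annihilate during $(t_1,t]$. These pairs have intensity at most $\rho(t_1)$, and each summand is at most $Cr/L$ in absolute value. Since $d\leq3$,
$$
\E{|\mathcal J|}\leq CL^{d-1}\rho(t_1)\leq CL^{d-1-3d/16}=o(L^{d/2}).
$$
Extending the time integral to $[0,t_1]$ costs at most $CL^{d-2}t_1^{1-d/4}=o(L^{d/2})$ in mean. On the lattice, replacing the discrete Laplacian by the continuous one costs $o(L^{d-2})\int_0^t\rho=o(L^{d/2})$.
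\end{proof}

The measures $a^L_\pm$ have intensity at most $Cs^{-d/4}$, up to rounding on the lattice, and this function is locally integrable. So the triples $(W^L,a^L_+,a^L_-)$ are tight, and no mass concentrates at $s=0$.

\begin{lemma}\label{lem:identify}
Let $(W,a_+,a_-)$ be a limit point. Then $a_\pm=u_\pm\,ds\,dx$ for a solution $u$ of~\eqref{eq:pde}.
\end{lemma}

\begin{proof}[{\bf Proof}]
By Lemma~\ref{lem:moments} and Fatou's lemma, $\|a_\pm(I\times Q)\|_p\leq C_p\vol{Q}\int_Is^{-d/4}ds$ for all intervals $I$ and cubes $Q$. Averaging over finer and finer dyadic boxes shows that $a_\pm$ have densities, which we also denote by $a_\pm$, and that $\|a_\pm(s,x)\|_p\leq C_ps^{-d/4}$ a.e.

We claim that $\min\{a_+,a_-\}=0$. Fix $\delta\in(0,1)$, and consider the box $K_{s,x}=[s,s+\delta^4]\times(x+[0,\delta)^d)$ with $s>0$. Let $t=sL^2$, and let $Q$ be a cube of side $R=\lceil\delta L\rceil+1$ containing $L(x+[0,\delta)^d)$. For $v\leq\delta^4L^2$, the expected number of particles that are alive and outside $Q$ at time $t$, and inside $Q$ at time $t+v$, is at most
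$$
C\rho(t)R^{d-1}\sqrt v\leq C\delta\rho(t)R^d .
$$
Also, with $m$ as in Lemma~\ref{lem:annih}, we have $m\leq A(R)+2m^2/(A(R)+m)$. That lemma therefore gives, for large $L$,
$$
\frac{\E{\min_\pm a^L_\pm(K_{s,x})}}{\delta^{d+4}}\leq\frac{A(R)}{\delta^dL^{d/2}}+C\big(\rho^L(s)-\rho^L(s+3\delta^2)\big)+C\delta\rho^L(s).
$$
The first term tends to $0$ as $L\to\infty$, because $d\leq3$. Integrate over $s\in[s_1,s_2]\subset(0,\infty)$ and over $x$ in a unit cube. The second term telescopes, and contributes at most $C\delta^2\rho^L(s_1)$. By Fatou's lemma,
$$
\iint\E{\min_\pm\frac{a_\pm(K_{s,x})}{\delta^{d+4}}}ds\,dx\leq C(s_1,s_2)\,\delta .
$$
As $\delta\to0$, the box averages converge in $L^1$ to the densities. This proves the claim.

Put $u=a_+-a_-$. By the claim, $a_\pm=u_\pm$ and $D_+a_+-D_-a_-=\Phi(u)$. Integrating the expression in Lemma~\ref{lem:conserve} against a test function of $s$ and passing to the limit shows that $u$ is a solution.
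\end{proof}

For uniqueness we use the parabolic maximum principle for strong solutions~\cite[Theorem~7.1]{Lieberman}, in the following form. Let $\alpha$ be measurable and bounded between positive constants. Suppose that $z$ is continuous on a bounded closed cylinder, that $\partial_sz$ and the spatial derivatives of $z$ up to order two are in $L^{d+1}$, and that $\partial_sz\leq\alpha\Delta z$ a.e. If $z\leq0$ on the parabolic boundary, then $z\leq0$ in the cylinder.

\begin{lemma}\label{lem:unique}
Two solutions $u,u'$ of~\eqref{eq:pde} with the same $W$ are almost surely equal a.e.
\end{lemma}

\begin{proof}[{\bf Proof}]
Let $w(s,x)=\frac12\int_0^s(\Phi(u)-\Phi(u'))(v,x)\,dv$. Subtracting the two equations gives $\Delta w=u-u'$. Hence $\partial_sw=\alpha\Delta w$ a.e., where $2\alpha$ is a measurable function with values between $D_+$ and $D_-$. The moment bounds give, for a.e.\ $(s,x)$,
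$$
\|w(s,x)\|_{12}+s\|\partial_sw(s,x)\|_{12}+s\|\Delta w(s,x)\|_{12}\leq Cs^{1-d/4}.
$$
By the interior Calder\'on--Zygmund estimate at each time, the first two spatial derivatives of $w$ are locally in $L^{12}$ for $s>0$. Since $12>d+1$, Morrey's inequality shows that $w$ is continuous there. After parabolic scaling, the same two estimates give
$$
\E{\sup\nolimits_{[s,2s]\times B(x,\sqrt s)}|w|^{12}}\leq Cs^{12(1-d/4)}.
$$
A unit cube is covered by $C(1+s^{-d/2})$ such balls, and $12(1-d/4)>d/2$. So, for any $S>0$,
$$
\sum_{j\geq1}\sum_{y\in\Z^d}(1+\|y\|)^{-12}\sup\nolimits_{[2^{-j}S,\,2^{1-j}S]\times(y+[0,1]^d)}|w|^{12}
$$
has finite expectation. Thus, almost surely, $|w(s,x)|\leq\omega(s)(1+\|x\|)$ on $(0,S]\times\R^d$, for a bounded function $\omega$ with $\omega(s)\to0$ as $s\to0$.

For $\delta>0$, put $z=w-\delta(1+\|x\|^2+d(D_++D_-)s)$. Then $\partial_sz\leq\alpha\Delta z$. Moreover, $z\leq0$ on the parabolic boundary of $(s_1,S)\times B(0,R)$ whenever $s_1$ is small and $R$ is large. Hence $z\leq0$, and letting $\delta\to0$ gives $w\leq0$. By symmetry $w=0$, so $u-u'=\Delta w=0$.
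\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:limit} and of Theorem~\ref{thm:equal} for $d\leq3$}]
Lemma~\ref{lem:identify} provides a solution. Given two limit points, couple them so that they have the same $W$ and are conditionally independent given $W$. By Lemma~\ref{lem:unique} they coincide. So the limit point is unique in law, and coupling it with itself shows that $u$ is a function of $W$.

By Lemma~\ref{lem:moments} and the bound $\rho^L(s)\leq Cs^{-d/4}$, the masses that $a^L_+$ gives to boxes are uniformly integrable. Hence
$$
L^{d/2-2}\int_0^{L^2}\rho(t)\,dt=\int_0^1\rho^L(s)\,ds\ \longrightarrow\ \Gamma:=\E{a_+([0,1]\times[0,1)^d)}.
$$
Since $\rho$ is monotone, this implies $t^{d/4}\rho(t)\to\gamma:=(1-d/4)\Gamma$. Thus $\rho^L(s)\to\gamma s^{-d/4}$, and $\E{u_\pm(s,x)}=\gamma s^{-d/4}$ a.e. If $\gamma$ were $0$, then $u$ would vanish, and~\eqref{eq:pde} would force $W=0$. So $\gamma>0$.
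\end{proof}

\section{Concluding remarks and questions}\label{sec:questions}

The process studied here models the reaction $A+B\to\emptyset$. The decay $t^{-d/4}$ was predicted by Ovchinnikov and Zeldovich~\cite{OZ} and by Toussaint and Wilczek~\cite{TW}. Lee and Cardy~\cite{LC} argued that unequal diffusivities change the constant but not the exponent. For equal jump rates on the lattice, Bramson and Lebowitz proved~\eqref{eq:order} and the order of $\rho(t)$ in~\cite{BL91}, announced the spatial structure in all dimensions in~\cite{BL91b}, and proved the Gaussian scaling limit for $d\leq3$ in~\cite{BL01}.

For general jump rates, Cabezas, Rolla and Sidoravicius~\cite{CRS} proved that $\rho(t)\geq c/t$. Johnson, Junge, Lyu and Sivakoff~\cite{JJLS}, starting from one particle per site, obtained the lower bound $t^{-d/4}$ for $d\leq3$ up to a logarithmic factor. Both papers also allow one type to be immobile, a case that we do not treat. For the detection time of a moving target, which is the benchmark in Theorem~\ref{thm:unequal}, see~\cite{PSSS,DGRS} and the survey~\cite{ADS}.

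Several ingredients of our proofs have appeared before. The single discrepancy in Lemma~\ref{lem:addone} is the tracer of~\cite{CRS,JJLS}, and the resulting monotonicity is familiar for stable matchings~\cite{HPPS}. Repeating an event periodically, as in Lemmas~\ref{lem:conc} and~\ref{lem:array}, is the idea behind chessboard estimates~\cite{FL}; here the FKG inequality takes the place of reflection positivity. Occupation times were used in~\cite{PSSS} to bound detection probabilities uniformly in the path of the target. Section~\ref{sec:upper} follows the division into fluctuations and annihilation in~\cite{BL91}. Van den Berg and Kesten~\cite{BK} derived a rate equation from a variance bound for coalescing walks. Equation~\eqref{eq:pde}, with regular initial data, is the fast-reaction limit of competition--diffusion systems~\cite{DHMP}.

Lemma~\ref{lem:conc} applies to other greedy matchings. Take two independent Poisson point processes of equal intensity in $\R^d$, and repeatedly match mutually closest pairs of opposite types. This is the two-color stable matching of Holroyd, Pemantle, Peres and Schramm~\cite{HPPS}. For the distance $X$ from a typical point to its partner, they proved that $\pr{X>x}\leq Cx^{-s(d)}$, where $s(1)=1/2$ and $s(d)<1/2$ for $d\geq2$. They also proved that $\E{X^{d/2}}=\infty$ for $d\leq2$. So the exponent in the next bound cannot be improved in the plane.

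\begin{corollary}
For the two-color stable matching in $\R^d$, we have $\pr{X>x}\leq Cx^{-d/2}$ for all $x>0$.
\end{corollary}

\begin{proof}[{\bf Proof}]
Let $\G$ consist of the pairs of opposite types at distance at most $x$, ordered by distance. The points with $X>x$ are those left unmatched by the greedy matching of $\G$. The expected number of chains with $m$ edges that start in a unit cube is at most $C(x)^m/m!$, so there is no infinite chain. The proofs of the first assertion of Lemma~\ref{lem:addone} and of Lemma~\ref{lem:conc} now apply without change. A cube $Q$ of diameter $x$ cannot contain unmatched points of both types. Hence $\lambda\pr{X>x}\vol{Q}\leq2\sqrt{2\lambda\vol{Q}}$, where $\lambda$ is the common intensity.
\end{proof}

In two cases our results stop at the order of magnitude. The first is $d=4$ with equal intensities. There we expect the two types to coexist in the limit and to solve the system
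$$
\partial_sa_\pm=\tfrac12D_\pm\Delta a_\pm-ka_+a_- ,
$$
with $a_+-a_-$ started from white noise. The proof of Lemma~\ref{lem:unique} does not extend to this case, since $s^{-d/4}$ is no longer integrable at $0$.

{\bf Question.} For $d=4$ and $\lambda_+=\lambda_-$, does $t\rho(t)$ converge for all diffusivities?

The second case is $d=1$ with $\lambda_->\lambda_+$. There, an initial excess of targets on an interval of length $\sqrt t$ has probability $e^{-\Theta(\sqrt t)}$, so it competes with the strategy behind~\eqref{eq:sharp}.

{\bf Question.} For $d=1$ and $\lambda_->\lambda_+$, does $t^{-1/2}\log\pr{T>t}$ converge, and if so, what is the limit?

\end{document}
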